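\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\DD{\mathbb{D}}
\def\A{\mathcal{A}}
\def\cR{\mathcal{R}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\W{\mathcal{W}}
\def\ff{\mathfrak{f}}
\def\pp{\mathfrak{p}}
\def\FS{\mathrm{Lag_{vc}}}
\def\db#1{\mathbf{D}^b(\operatorname{coh}(#1))}
\def\Hom{\operatorname{Hom}}
\def\Tw{\operatorname{Tw}^w}
\def\Cl{\operatorname{Cl}}
\def\hor{\operatorname{hor}}

\title[Mirror symmetry for noncommutative toric orbifolds]
{Mirror symmetry for projective toric orbifolds and their noncommutative deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

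Toric varieties are the setting in which Kontsevich's Homological Mirror Symmetry (HMS) conjecture can be examined most closely. Their mirrors, found by Batyrev, Givental, Hori and Vafa, are Landau-Ginzburg models given by a Laurent polynomial $W$ on a torus $X\simeq(\C^*)^n$. The A-branes of such a model form Seidel's category of Lagrangian vanishing cycles $\FS(W)$ \cite{Se1}. HMS predicts that its derived category is that of coherent sheaves on the toric variety.

The torus $X$ carries non-exact K\"ahler forms and B-fields, which supply $\binom n2$ complex parameters. Auroux, Katzarkov and Orlov \cite{AKO} discovered that these parameters make the toric variety noncommutative. They proved this for weighted projective planes, and asked for an extension to general noncommutative toric varieties. We answer their question in the projective case, extending their theorem in two directions:

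\begin{itemize}
\item The weighted projective plane is replaced by an arbitrary projective toric orbifold, of any dimension, Fano or not.
\item We allow every K\"ahler form for which the vanishing cycles exist and, when the anticanonical class is nef, every non-degenerate Morse Laurent polynomial with the right Newton polytope.
\end{itemize}

We first describe the two sides. Let $N$ and $M$ be dual lattices of rank $n\ge2$. Let $Y$ be the toric orbifold, viewed as a smooth stack, defined by a projective simplicial fan in $N_\R$ and nonzero vectors $v_1,\dots,v_k\in N$, one on each ray. Given $\theta_{ij}\in\C^*$ with $\theta_{ii}=\theta_{ij}\theta_{ji}=1$, the noncommutative orbifold $Y_\theta$ is obtained by imposing the relations $x_ix_j=\theta_{ij}x_jx_i$ on the homogeneous coordinates (\S\ref{ss:coh}). Define $q(\theta)\in\Hom(\Lambda^2M,\C^*)$ by
\[
q(\theta)(m,m')=\prod_{i,j}\theta_{ij}^{\langle m,v_i\rangle\langle m',v_j\rangle}.
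\]

On the torus $X=\Hom(N,\C^*)$, for $c\in(\C^*)^k$, put
\[
W_c=\sum_i c_iz^{v_i},\qquad \varphi_c=\sum_i|c_iz^{v_i}|.
\]
By a \emph{mirror} of $Y$ we mean a pair $(U,W)$ of one of the following two types, where the critical points of $W$ in $U$ are assumed to be Morse.

\begin{itemize}
\item[(a)] The class $-K_Y$ is nef, $U=X$, and $W$ is a Laurent polynomial with Newton polytope $\Delta=\mathrm{conv}(v_i)$ which is \emph{non-degenerate}: its truncation $W_\Gamma$ to any proper face $\Gamma$ of $\Delta$ has no critical point in $X$.
\item[(b)] The orbifold $Y$ is arbitrary, $U=\{\varphi_c<1\}$ and $W=W_c$, where the toric divisor with coefficients $-\log|c_i|$ lies deep in the ample cone (Definition \ref{def:deep}). In this case all arcs are drawn in the disc $\{|w|\le\frac12\}$, which contains the critical values.
\end{itemize}

Mirrors of type (b) exist for every $Y$. Some restriction of the domain is unavoidable when $-K_Y$ is not nef, as is shown for Hirzebruch surfaces in \cite[\S5]{AKO}; see also \cite{Au}. In both cases $H_2(U,\Z)=\Lambda^2M$. Our main result is the following.

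\begin{theo}\label{thm:main}
\textbf{HMS holds for all projective toric orbifolds and all their toric noncommutative deformations.}
Precisely, let $(U,W)$ be a mirror of $Y$. Let $\omega$ be a K\"ahler form and $B$ a closed real $2$-form on $U$, and let $\{\gamma_j\}$ be a system of arcs over which the Lefschetz thimbles exist. Then
\[
D(\FS(W,\{\gamma_j\}))\simeq\db{Y_\theta}\qquad\text{whenever}\qquad q(\theta)=\exp(i[B+i\omega]).
\]
For each mirror, every $\theta$ arises from some such $\omega$ and $B$.
\end{theo}

For instance, if $\gcd(a_0,\dots,a_n)=1$, then $W=z_0+\dots+z_n$ on $\{z_0^{a_0}\cdots z_n^{a_n}=1\}$ is a mirror of type (a) of $\mathbb P(a_0,\dots,a_n)$. The theorem thus covers all the noncommutative deformations of this space constructed in \cite[\S2]{AKO}. For $n=2$ it gives the main theorem of that paper.

Much is known in the commutative case, where $\omega$ is exact and $B=0$. Categories of vanishing cycles were computed by Ueda and Yamazaki for toric orbifolds of toric del Pezzo surfaces \cite{UY}, by Futaki and Ueda for $\mathbb P^n$ \cite{FU}, and by Kerr for weighted projective spaces \cite{Ke}. General toric varieties have been treated with other models of the A-branes, first by Abouzaid \cite{Ab}. The coherent-constructible correspondence of Bondal, Fang-Liu-Treumann-Zaslow \cite{FLTZ} and Kuwagaki \cite{Ku}, combined with the work of Ganatra, Pardon and Shende \cite{GPS2}, identifies $\db Y$ with a partially wrapped Fukaya category. In the Fano case, Gammage-Shende \cite{GS} and Zhou \cite{Zho} relate its stop to a fiber of $W$. We take the theorems of \cite{GPS1,GPS2,Ku} as input.

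The earlier results known to us for non-exact forms concern surfaces \cite{AKO,AKO2,Si}. A twisted coherent-constructible correspondence for noncommutative toric varieties is sketched in the introduction of \cite{CLS}.

The theorem does not describe the sheaves that correspond to individual vanishing cycles, and it says nothing about non-toric deformations. However, we show that for $n\ge3$ and very general $\theta$, all first-order deformations of $\db{Y_\theta}$ are toric (Proposition \ref{prop:complete}).

In Section \ref{sec:alg} we describe $\db{Y_\theta}$ as a twist of $\db Y$. In Section \ref{sec:fs} we show that the class $[B+i\omega]$ acts on the category of vanishing cycles by the same twist, and we outline the proof. Section \ref{sec:exact} studies one exact mirror, and Section \ref{sec:general} reduces all other mirrors to it. Section \ref{sec:remarks} discusses the remaining deformations.

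\section{Noncommutative toric orbifolds}\label{sec:alg}

\subsection{Coherent sheaves on $Y_\theta$}\label{ss:coh}

We identify each cone $\sigma$ of the fan with the set of indices of its rays. The other subsets of $\{1,\dots,k\}$ are called \emph{non-faces}. Embed $M$ in $\Z^k$ by $m\mapsto(\langle m,v_i\rangle)_i$, and put $\Cl=\Z^k/M$. This group grades the algebra
\[
S_\theta=\C\langle x_1,\dots,x_k\rangle/(x_ix_j-\theta_{ij}x_jx_i).
\]
Let $\pp_I$ be the ideal generated by the $x_i$ with $i\in I$.

\begin{defi}
The category $\operatorname{coh}(Y_\theta)$ is the quotient of the category of finitely generated $\Cl$-graded left $S_\theta$-modules by the Serre subcategory generated by the modules $(S_\theta/\pp_I)(d)$, where $I$ is a non-face and $d\in\Cl$.
\end{defi}

For $\theta=1$ we omit the subscript, and we recover the coherent sheaves on $Y$ \cite{BCS}. For weighted projective spaces we recover the categories of \cite{AKO}. That paper uses right modules, and our $\theta$ is its $\theta^{\rm an}$.

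For an $A_\infty$-category $\A$, let $D(\A)$ be its split-closed derived category. We write the inputs of a product $m_d(a_1,\dots,a_d)$ in the order in which they are applied. Let $\cR_\theta$ be the category of the free modules $S_\theta(d)$. Thus $\cR_\theta(d,d')=(S_\theta)_{d'-d}$ and $m_2(f,g)=fg$.

\begin{lemma}\label{l:quot}
The category $\db{Y_\theta}$ is the quotient of $D(\cR_\theta)$ by the thick subcategory generated by the modules $(S_\theta/\pp_I)(d)$, for $I$ a non-face.
\end{lemma}

\begin{proof}
The fan is complete, so $\sum a_iv_i=0$ for some positive integers $a_i$. This gives a homomorphism $\Cl\to\Z$ for which every $x_i$ has positive degree. Hence finitely generated graded modules over the skew polynomial rings $S_\theta$ and $S_\theta/\pp_I$ have finite free resolutions. In particular $D(\cR_\theta)$ is the bounded derived category of graded $S_\theta$-modules.

Every module in the Serre subcategory has a finite filtration whose quotients are each killed by some $\pp_I$. So the thick subcategory in the statement consists of all complexes with cohomology in the Serre subcategory. The quotient by these complexes is the bounded derived category of the Serre quotient \cite[Theorem 3.2]{Mi}.
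\end{proof}

\subsection{Weighted categories and their twists}

We call an $A_\infty$-category \emph{weighted} if its morphism spaces have an additional grading by $M$, the \emph{weight} $|a|$, which is additive under all the $m_d$. Weighted functors are defined similarly. A twisted complex is weighted if its multiplicity spaces are graded by $M$ and its differential has weight $0$. These complexes, with morphisms of all weights, form a weighted category $\Tw\A$.

Let $\beta:M\times M\to\C^*$ be a bicharacter, and put $\beta(a_1,\dots,a_d)=\prod_{s<t}\beta(|a_s|,|a_t|)$. The \emph{twist} $\A^\beta$ has the same objects and morphism spaces as $\A$, with products
\[
m_d^\beta(a_1,\dots,a_d)=\beta(a_1,\dots,a_d)\,m_d(a_1,\dots,a_d).
\]
All the terms of an $A_\infty$-relation are multiplied by the same factor, so $\A^\beta$ is an $A_\infty$-category. The same formula twists weighted functors. For algebras this is a special case of the construction of \cite{Zha}. A functor inducing an equivalence on $D(\cdot)$ will be called a Morita equivalence.

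\begin{lemma}\label{l:morita}
Twisting takes weighted Morita equivalences to Morita equivalences. It commutes with the $A_\infty$-quotient by a set of objects.
\end{lemma}

\begin{proof}
Multiplication of $a_1\otimes\dots\otimes a_d$ by $\beta(a_1,\dots,a_d)$ identifies any bar complex formed with the $m_d^\beta$ with the one formed with the $m_d$. The morphism spaces of a quotient are bar complexes, which gives the second claim.

Twisting does not change the linear term of a functor, so it preserves full faithfulness. An object $P$ is split-generated by a subcategory $\A$ if and only if its unit lies in the image of
\[
H^0\bigl(\hom(P,\cdot)\otimes_\A\hom(\cdot,P)\bigr)\to H^0\hom(P,P)
\]
(see \cite[Appendix A]{Ab2}). The same rescaling shows that this condition is unaffected by twisting.
\end{proof}

A category is \emph{directed} if it has finitely many ordered objects $L_j$ and finite-dimensional morphism spaces, with $\hom(L_j,L_j)=\C$ and $\hom(L_i,L_j)=0$ for $i>j$. Every object of its derived category is a twisted complex. By the Yoneda embedding, a weighted directed category is quasi-isomorphic to a weighted directed DG category. The next lemma is a form of the familiar fact that rigid objects are gradable; compare \cite{KMV}.

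\begin{lemma}\label{l:lift}
Let $\A$ be a weighted directed DG category. Every $P\in D(\A)$ with $\Hom(P,P[1])=0$ is isomorphic to a weighted twisted complex.
\end{lemma}

\begin{proof}
Write $P=(\bigoplus V_j\otimes L_j,\partial)$, and let $\mathfrak e$ be the DG algebra of endomorphisms of $\bigoplus V_j\otimes L_j$. The unit group $G$ of $\mathfrak e^0$ acts by gauge transformations on the scheme of Maurer-Cartan elements in $\mathfrak e^1$. The torus $T=\Hom(M,\C^*)$ also acts, through the weights of $\A$.

The hypothesis says that $G\partial$ has the same tangent space at $\partial$ as the scheme, so this orbit is open. The irreducible variety $(G\rtimes T)\partial$ is then a union of open $G$-orbits, hence equal to $G\partial$. Thus the stabilizer of $\partial$ in $G\rtimes T$ surjects onto $T$. The kernel is the unit group of the algebra of closed endomorphisms of degree $0$, so it is connected. A maximal torus of the stabilizer therefore surjects onto $T$ with connected kernel, and this surjection has a section.

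The group $G\rtimes T$ is the semidirect product of a unipotent group with $\prod\mathrm{Aut}(V_j)\times T$. After a gauge transformation, the section lies in the latter subgroup. It then defines $M$-gradings of the $V_j$ for which $\partial$ has weight $0$.
\end{proof}

\subsection{A description of the derived category of $Y_\theta$}

We identify $T$ with the open orbit $\operatorname{Spec}\C[M]$ of $Y$.

\begin{prop}\label{prop:recog}
Let $\A$ be a weighted directed category, and let $\Phi:D(\A)\to\db Y$ be an equivalence which lifts to the DG enhancements. Assume that the groups $H^0(T,\Phi P)$, for $P\in\Tw\A$, can be made into $M$-graded $\C[M]$-modules so that morphisms of weight $m$ induce maps of degree $m$. If $\beta(m,m')/\beta(m',m)=q(\theta)(m,m')$, then
\[
D(\A^\beta)\simeq\db{Y_\theta}.
\]
\end{prop}

\begin{proof}
We may assume that $\A$ is a DG category. Choose a representative $\hat d\in\Z^k$ of each $d\in\Cl$. Make $\cR$ a weighted category by giving the monomial $x^a\in\cR(d,d')$ the weight $a+\hat d-\hat d'\in M$.

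Since $H^1(Y,\cO)=0$, Lemma \ref{l:lift} gives objects $P_d\in\Tw\A$ with $\Phi P_d\simeq\cO(d)$. The $\C[M]$-module $H^0(T,\cO(d))$ is free of rank one, and its generators are the multiples of Laurent monomials of degree $d$. Every $M$-graded $\C[M]$-module has a homogeneous basis, so these monomials are homogeneous. Shift the weights of $P_d$ so that $x^{\hat d}$ has degree $0$. An element $f$ of $\Hom(P_d,P_{d'})=S_{d'-d}$ is determined by $fx^{\hat d}$. Hence the weights on $\Hom(P_d,P_{d'})$ are those of $\cR(d,d')$.

There are no negative Ext groups between the $P_d$. Truncating their morphism complexes in degrees $\le0$ therefore gives a weighted DG subcategory quasi-isomorphic to $\cR$. We obtain a weighted functor $\iota:\Tw\cR\to\Tw\A$, and $\Phi\iota$ is the functor that takes a complex of free modules to its complex of sheaves. Let $\cN\subset\Tw\cR$ consist of the Koszul resolutions of the modules $(S/\pp_I)(d)$, for $I$ a non-face. By Lemma \ref{l:quot} with $\theta=1$, both weighted functors
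\[
\Tw\cR/\cN\longrightarrow\Tw\A/\iota\cN\longleftarrow\A
\]
are Morita equivalences. By Lemma \ref{l:morita}, $D(\A^\beta)$ is the split closure of $D(\cR^\beta)/\langle\cN\rangle$.

It remains to identify this quotient. In $S_\theta[x_1^{-1},\dots,x_k^{-1}]$, the monomials with exponents $m,m'\in M$ have commutator $q(\theta)(m,m')$. So we can rescale them to elements $y^m$ with $y^my^{m'}=\beta(m,m')y^{m+m'}$. Let $e_d$ be a monomial with exponent $\hat d$. Sending the monomial of weight $m$ in $\cR(d,d')$ to $e_d^{-1}y^me_{d'}$ defines an isomorphism $\cR^\beta\simeq\cR_\theta$.

If $P\in\cN$ resolves $(S/\pp_I)(d)$, then $H^*\hom(\cdot,P)$ is the quotient of $\cR(\cdot,d)$ by the span of the monomials in $\pp_I$. This stays true after twisting, so $P$ becomes $(S_\theta/\pp_I)(d)$. We conclude by Lemma \ref{l:quot}, since the bounded derived category of an abelian category is split-closed.
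\end{proof}

\section{Categories of vanishing cycles}\label{sec:fs}

\subsection{The directed category and its weights}\label{ss:def}

Write points of $X$ as $z=\exp(u+i\vartheta)$, with $u\in M_\R$ and $\vartheta\in M_\R/2\pi M$. Let $U\subset X$ be a nonempty set of the form $\{\varphi_c<a\}$, where $a\le\infty$. The function $\varphi_c$ is a proper strictly convex function of $u$, hence strictly plurisubharmonic. The universal cover $\tilde U$ is convex, with deck group $M$.

Let $W$ be a holomorphic Morse function on $U$ with finitely many critical points, and let $F$ be a smooth fiber. A \emph{system of arcs} joins the base point $W(F)$ to the critical values by embedded arcs, which are otherwise disjoint and are ordered clockwise. We say that the \emph{thimbles exist} for a K\"ahler form $\omega$ if parallel transport out of each critical point is defined along its whole arc. We then have compact Lagrangian discs $D_1,\dots,D_l\subset U$, whose boundaries are the vanishing cycles $L_j\subset F$. Critical points with the same value share an arc. Their vanishing cycles are disjoint, and we order them arbitrarily.

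We recall the definition of $\FS(W,\{\gamma_j\})$ from \cite{Se1} and \cite[\S\S3.1, 4.8]{AKO}. Move the $D_j$ by small Hamiltonian isotopies preserving $F$, so that the $L_j$ meet transversely in $F$ and have no triple points. The $L_j$ inherit spin structures from the thimbles, and gradings with respect to the invariant volume form of $X$. Choose $1$-forms $\alpha_j$ on $D_j$ with $d\alpha_j=-B$. The category is directed, and for $i<j$ the space $\hom(L_i,L_j)$ has basis $L_i\cap L_j$. The product $m_d$ counts rigid pseudo-holomorphic polygons $\psi$ in $F$ whose sides $\partial_s\psi$ lie on $L_{j_0},\dots,L_{j_d}$, in counterclockwise order. Each polygon has coefficient $\pm e^{I(\psi)}$, where
\[
I(\psi)=i\int_\psi(B+i\omega)+i\sum_{s=0}^d\int_{\partial_s\psi}\alpha_{j_s}.
\]
We use domain-dependent tame almost-complex structures which are standard outside a compact set. The maximum principle for $\varphi_c$ then confines the polygons.

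Choose lifts $\tilde D_j\subset\tilde U$. A point $y\in L_i\cap L_j$ with $i<j$ has a unique lift $\hat y\in\tilde D_i$. We define its weight $|y|\in M$ by the condition $\hat y\in\tilde D_j+|y|$.

\subsection{The role of the complexified K\"ahler class}

Let $\eta=i[B+i\omega]$, viewed as a complex-valued alternating form on $M$.

\begin{lemma}\label{l:stokes}
Spheres in $F$, and discs with boundary on a single $L_j$, have zero area. There are constants $a(y)\in\C$ such that every polygon $\psi$ with inputs $y_1,\dots,y_d$ and output $y_0$ satisfies $|y_0|=|y_1|+\dots+|y_d|$ and
\begin{equation}\label{eq:stokes}
I(\psi)=\sum_{s=1}^d a(y_s)-a(y_0)+\frac12\sum_{1\le s<t\le d}\eta(|y_s|,|y_t|).
\end{equation}
\end{lemma}

\begin{proof}
Put $\xi=\vartheta/2\pi$. The form $i(B+i\omega)$ is cohomologous to the constant form $\eta$ in the variables $\xi$. So on $\tilde U$ it has a primitive $\nu=\nu_0+\frac12\eta(\xi,d\xi)$, where $\nu_0$ is invariant under $M$. The form $\nu+i\alpha_j$ is closed on the disc $\tilde D_j$; let $g_j$ be a primitive. On $\tilde D_j+m$, a primitive is then
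\[
g_{j,m}(x)=g_j(x-m)+\tfrac12\eta(m,\xi(x)).
\]
Spheres and discs lift to $\tilde U$, so the first claim follows from Stokes' theorem.

For $y\in L_i\cap L_j$, put $a(y)=g_{i,0}(\hat y)-g_{j,|y|}(\hat y)$. Substitution gives
\begin{equation}\label{eq:jump}
g_{i,m}(\hat y+m)-g_{j,m+|y|}(\hat y+m)=a(y)+\tfrac12\eta(m,|y|).
\end{equation}
Lift $\psi$ so that $\partial_0\psi$ lies on $\tilde D_{j_0}$. Then $\partial_s\psi$ lies on $\tilde D_{j_s}+|y_1|+\dots+|y_s|$, and the case $s=d$ gives the weight of $y_0$. By Stokes' theorem, $I(\psi)$ is the sum of the jumps of the primitives at the corners. The jump at $y_0$ is $-a(y_0)$. The jump at $y_t$ is given by \eqref{eq:jump} with $m=|y_1|+\dots+|y_{t-1}|$.
\end{proof}

The form $\omega$ need not be exact on $F$ when $n\ge3$. However, the lemma excludes bubbling, and it shows that the area $-\mathrm{Re}\,I(\psi)$ depends only on the corners of $\psi$. Exactness serves only these two purposes in the construction of directed categories and in the proof of their independence of choices \cite{Se2}. Those arguments therefore apply here, and all counts are finite. They respect weights, because every disc involved lifts to $\tilde U$.

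\begin{defi}
Let $\A=\A(W,\omega,\{\gamma_j\})$ be the weighted directed category obtained by counting each polygon with its sign only.
\end{defi}

Replacing each generator $y$ by $e^{-a(y)}y$ and using \eqref{eq:stokes}, we obtain:

\begin{prop}\label{prop:twist}
The category $\FS(W,\{\gamma_j\})$ is isomorphic to $\A^\beta$, where $\beta=\exp(\eta/2)$.
\end{prop}

The category $\A$ is invariant under deformations, even when they change the cohomology class of $\omega$. The proof is an instance of Fukaya's trick \cite{Fu}.

\begin{lemma}\label{l:deform}
Let $(U_t,\omega_t,F_t,D_{j,t})$, $t\in[0,1]$, be a smooth family. Here $\omega_t$ is K\"ahler, $F_t\subset U_t$ is a smooth fiber of a holomorphic function, and the $D_{j,t}$ are Lagrangian discs whose boundaries are Lagrangian in $F_t$. Then the weighted quasi-isomorphism class of the resulting category $\A_t$ does not depend on $t$.
\end{lemma}

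\begin{proof}
It suffices to work near one value $t_0$. Perturbing by fixed Hamiltonians, we may assume that the spheres $L_{j,t}$ are in general position for all $t$ near $t_0$. Write $\varphi$ for the function defining $U_t$. Choose $a_1<a_2<a_3$ in an interval of regular values of $\varphi$ on $F_{t_0}$, above its values on the spheres.

A configuration with only transverse double points is stable under small deformations. So we can identify the manifolds $F_t\cap\{\varphi\le a_3\}$ with one another, smoothly in $t$, in such a way that the spheres and the restriction of $\varphi$ to $\{\varphi\ge a_1\}$ are independent of $t$. The form $\omega_t$ and the complex structure $J_t$ still vary.

Choose regular almost-complex structures for $t_0$, equal to $J_{t_0}$ where $\varphi\ge a_1$. They range over a compact set, so $\omega_t$ tames them for $t$ near $t_0$. Modify them slightly on $\{a_2\le\varphi\le a_3\}$, independently of the domain, so that they extend by $J_t$ to the rest of $F_t$. The function $\varphi$ remains plurisubharmonic where $\varphi\ge a_1$, so all polygons stay in $\{\varphi\le a_1\}$. The moduli spaces for $t$ and $t_0$ are therefore identical. So are their orientations, and the degrees and weights of the corners.
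\end{proof}

\subsection{Structure of the proof of Theorem \ref{thm:main}}

The bicharacter $\exp(\eta/2)$ has commutator $\exp(i[B+i\omega])$. By Proposition \ref{prop:twist}, it therefore suffices to show that $\A$ satisfies the hypotheses of Proposition \ref{prop:recog}.

In \S\ref{sec:exact} we do this for $W_c$, with $c$ positive, and the exact form $dd^c\varphi_c$. This potential is chosen because $\varphi_c$, $\mathrm{Re}\,W_c$ and $\mathrm{Im}\,W_c$ then nearly span a copy of $\mathfrak{sl}_2(\R)$ under the Poisson bracket. This gives a direct comparison of a fiber of $W_c$ with the Legendrian of \cite{FLTZ}, with no Fano hypothesis. In \S\ref{sec:general} we join an arbitrary mirror to this one through a family in which the thimbles exist, and we apply Lemma \ref{l:deform}.

\section{An exact mirror}\label{sec:exact}

\subsection{The superpotential and the K\"ahler potential}

For a maximal cone $\sigma$, let $z_\sigma\in X$ be the positive real point at which $|c_iz^{v_i}|=1$ for all $i\in\sigma$. The \emph{depth} of $c$ is
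\[
\tau=\min_{\sigma,\ j\notin\sigma}\bigl(-\log|c_jz_\sigma^{v_j}|\bigr).
\]
It is a minimum of linear functions of the numbers $-\log|c_i|$. It is positive (resp.\ nonnegative) exactly when the toric divisor with these coefficients is ample (resp.\ nef). Since $Y$ is projective, it takes arbitrarily large values. Put $\delta=e^{-\tau/k}$. The constants implicit in $O(\cdot)$ in this section depend only on the fan and the $v_i$.

\begin{defi}\label{def:deep}
We call $c$ \emph{deep} if $\tau>\tau_0$. Here $\tau_0$ depends only on $Y$, and is large enough for the finitely many estimates of this section.
\end{defi}

Write $\varphi=\varphi_c$, $W=W_c=f_1+if_2$, and $c_iz^{v_i}=\rho_ie^{i\vartheta_i}$. The map $u\mapsto p=d\varphi=\sum\rho_iv_i$ is a diffeomorphism $M_\R\to N_\R$. In the coordinates $(p,\vartheta)$ we have
\[
\lambda:=d^c\varphi=-d\varphi\circ J=\langle p,d\vartheta\rangle.
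\]
Thus $(X,\lambda)$ is the cotangent bundle of the torus $M_\R/2\pi M$, with Liouville field $Z=p\,\partial_p$. We use the bracket $\{g,h\}=g_p\cdot h_\vartheta-g_\vartheta\cdot h_p$.

Let $\rho_i^0(p)\ge0$ be the piecewise linear functions such that $p=\sum\rho_i^0(p)v_i$ and $\{i:\rho_i^0(p)>0\}$ is a cone.

\begin{lemma}\label{l:sl2}
On $\{\varphi\le1\}$ the following identities hold up to errors $O(\delta)$:
\begin{gather*}
\rho_i=\rho_i^0(p),\qquad Z\varphi=\varphi,\qquad ZW=W,\\
\{f_1,f_2\}=\varphi,\qquad\{\varphi,f_2\}=f_1,\qquad\{\varphi,f_1\}=-f_2.
\end{gather*}
\end{lemma}

\begin{proof}
Let $I$ be a non-face, and let $\sigma$ be a maximal cone containing $v=\sum_{i\in I}v_i$. If $\varphi(z)\le1$, then $|z^{v_j}|\le z_\sigma^{v_j}$ for $j\in\sigma$, and so $|z^v|\le z_\sigma^v$. Hence
\[
\prod_{i\in I}\rho_i(z)\le\prod_{i\in I}\rho_i(z_\sigma)\le e^{-\tau}=\delta^k.
\]
It follows that, at any given point, the indices with $\rho_i>\delta$ lie in one maximal cone, which we now call $\sigma$. Thus $p=\sum_{i\in\sigma}\rho_iv_i+O(\delta)$. The $\rho^0_i$ are Lipschitz, which gives the first identity.

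Let $H=\sum\rho_i\,v_i\otimes v_i$ be the Hessian of $\varphi$, and let $\partial_{v}$ denote differentiation in $p$ in the direction $v$. Put
\[
A_{ij}=\rho_j\,\partial_{v_j}\rho_i=\rho_i\rho_jH^{-1}(v_i,v_j).
\]
Then $A_{ij}=\sqrt{\rho_i\rho_j}\,\Pi_{ij}$, where $\Pi$ is the orthogonal projection of $\R^k$ onto the space of vectors $(\sqrt{\rho_i}\langle m,v_i\rangle)_i$, $m\in M_\R$.

Let $e_j$ be the standard basis of $\R^k$. The vector $b_j=(1-\Pi)\sqrt{\rho_j}\,e_j$ has length $O(\sqrt\delta)$. This is clear for $j\notin\sigma$. For $j\in\sigma$, take the element $m$ with $\langle m,v_j\rangle=1$ and $\langle m,v_i\rangle=0$ for the other $i\in\sigma$. Now $\mathrm{diag}(\rho_i)-A$ is the Gram matrix of the $b_j$, so $A=\mathrm{diag}(\rho_i)+O(\delta)$. The remaining identities follow from
\begin{gather*}
Z\rho_i=\sum_jA_{ij},\qquad\{f_1,f_2\}=\sum_{i,j} A_{ij}\cos(\vartheta_i-\vartheta_j),\\
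\{\varphi,f_2\}=\sum_{i,j} A_{ij}\cos\vartheta_j,\qquad\{\varphi,f_1\}=-\sum_{i,j} A_{ij}\sin\vartheta_j.\qedhere
\end{gather*}
\end{proof}

For deep $c$, the set $\{\varphi<1\}$ is nonempty: it contains the points where $\rho_i=1/2n$ for all $i$ in a maximal cone. So it contains the zero section, where $\varphi$ is minimal, and there $\varphi=O(\delta)$.

Let $\DD_r$ be the closed disc of radius $r$, and put $\DD=\DD_{1/2}$ and $\lambda_\DD=\frac12(x\,dy-y\,dx)$.

\begin{defi}
A pair $(W,\varphi)$ is \emph{convex over} $\DD_r$ if the critical points of $W$ in $\{\varphi\le1\}$ lie in $\{\varphi<\frac34,\ |W|<r\}$, and if $dW$ and $\partial\varphi$ are linearly independent on $\{\frac34\le\varphi\le1,\ |W|\le r\}$.
\end{defi}

\begin{lemma}\label{l:box}
For deep $c$, the pair $(W_c,\varphi_c)$ is convex over $\DD$. For all $K\ge0$, the Liouville field $Z_K$ of $\lambda_K=\lambda+KW^*\lambda_\DD$ points outwards along both faces of
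\[
E=\{\varphi\le1,\ |W|\le\tfrac12\}.
\]
The same holds for $Z_\infty=\lim_{K\to\infty}Z_K$.
\end{lemma}

\begin{proof}
At a critical point $\{f_1,f_2\}=0$, so $|W|\le\varphi=O(\delta)$.

Now suppose that $\frac12\le\varphi\le1$. The horizontal lift of $\zeta=\zeta_1+i\zeta_2\in\C$ is
\[
\hor(\zeta)=\bigl(\zeta_1\{\cdot,f_2\}-\zeta_2\{\cdot,f_1\}\bigr)/\{f_1,f_2\}.
\]
Hence $\hor(\zeta)\varphi=\mathrm{Re}(\bar\zeta W)/\varphi+O(\delta)$ for bounded $\zeta$. The Liouville field of the fibers is $Z^v=Z-\hor(ZW)$, and
\[
Z^v\varphi=\varphi-|W|^2/\varphi+O(\delta).
\]
This is positive when $\varphi\ge\frac34$ and $|W|\le\frac12$, which proves convexity.

Splitting the equation $\iota_{Z_K}d\lambda_K=\lambda_K$ into vertical and horizontal parts gives $Z_K=Z^v+\hor(\zeta_K)$, where $\zeta_K$ is a convex combination of $ZW$ and $W/2$. So $\zeta_K=\kappa W+O(\delta)$ with $\frac12\le\kappa\le1$, and $\zeta_\infty=W/2$. This vector points outwards where $|W|=\frac12$. On the face $\varphi=1$ we get $Z_K\varphi=1-(1-\kappa)|W|^2+O(\delta)>0$.
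\end{proof}

In particular $(E,\lambda)$ is a Liouville domain with corners, and its completion is $X$. The piece of fiber $F=\{W=\frac12,\ \varphi\le\frac34\}$ is a Liouville hypersurface in its boundary. Using the flow of $Z$, we view $F$ as a subset of the cosphere bundle $\partial_\infty X$.

\subsection{Partially wrapped categories}\label{ss:wrapped}

For a closed set $\ff\subset\partial_\infty X$, called the stop, let $\W(\ff)$ be the partially wrapped Fukaya category over $\C$. The cotangent fibers have constant phase for the invariant volume form, so its gradings agree with those of \S\ref{ss:def}. We use the following results.

\begin{itemize}
\item[(W1)] \cite[\S\S1.1, 2]{GPS1} An inclusion $\ff\supset\ff'$ induces a functor $\W(\ff)\to\W(\ff')$. For a decreasing sequence of stops, $\W(\bigcap\ff_\nu)=\varinjlim\W(\ff_\nu)$. Deformations of Liouville pairs induce equivalences. The morphism group $HW(L,L')$ equals $\varinjlim HF(L^t,L')$, for any positive isotopy $L^t$ whose end leaves every compact subset of $\partial_\infty X\setminus\ff$.

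\item[(W2)] \cite[\S8.6]{GPS1} The partially wrapped category of a Lefschetz fibration with Liouville fiber, stopped at a fiber at infinity, is generated by the thimbles.

\item[(W3)] Let
\[
\Lambda=\{(p,\vartheta):\ e^{i\langle\vartheta,v_i\rangle}=1\text{ whenever }\rho_i^0(p)>0\}\subset\partial_\infty X.
\]
For $\ff=\Lambda$ or $\emptyset$, the category $D(\W(\ff))^{\rm op}$ is equivalent to that of compact objects among sheaves on $M_\R/2\pi M$ with microsupport at infinity in $\ff$. These equivalences are compatible with removing the stop and with open inclusions of base manifolds, and cotangent fibers corepresent stalks \cite[Theorem 1.1, Proposition 1.3]{GPS2}.

\item[(W4)] \cite[Theorem 1.2]{Ku} These two sheaf categories are equivalent to $\db Y$ and $\db T$. The first equivalence is glued from toric charts, so the functor between them is restriction. Under the second, the monodromy along $m\in M$ becomes the character $m$, up to a global sign.
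\end{itemize}

All these equivalences lift to the DG enhancements. Composing (W3) and (W4) with the duality $\mathbf R\mathcal Hom(\cdot,\cO)$, we identify $D(\W(\Lambda))\to D(\W(\emptyset))$ with the restriction functor $\db Y\to\db T$. A suitably graded cotangent fiber $L_*\in\W(\emptyset)$ corresponds to $\cO_T$.

The Lagrangians equipped with a lift to $\tilde X$ form a weighted subcategory of $\W(\ff)$, with weights defined as in \S\ref{ss:def}. Indeed, polygons lift to $\tilde X$ and continuation elements are homogeneous. The functors in (W1) respect weights.

\begin{lemma}\label{l:loops}
The weight grading on $HW(L_*,L_*)=\C[M]$ is the standard grading or its negative.
\end{lemma}

\begin{proof}
The units of an $M$-graded domain are homogeneous. So the character $m$ has a weight $g(m)$, for some $g\in\mathrm{End}(M)$. Moving $L_*$ around a loop gives an automorphism whose weight is the class of the loop, so $g$ is surjective. For primitive $m$, apply (W3) to a tubular neighborhood of a closed geodesic in the class $m$. It shows that the character $m$ comes from the cotangent bundle of this neighborhood, so $g(m)\in\Z m$. Hence $g=\pm1$.
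\end{proof}

Negating all weights does not change $\A^\beta$, so we will ignore this sign.

\begin{lemma}\label{l:shrink}
Let $\phi^t$ be a contact flow on $\partial_\infty X$ with $\phi^t(\ff)\subset\ff$ for $t\ge0$. Then $\W(\ff)\to\W(\bigcap_t\phi^t(\ff))$ is an equivalence.
\end{lemma}

\begin{proof}
Extend $\phi^t$ to a Hamiltonian flow on $X$. If $L$ avoids $\ff$, then the isotopy $\phi^s(L)$, $0\le s\le t$, avoids $\phi^t(\ff)$. Its continuation maps identify the functor $\W(\ff)\to\W(\phi^t(\ff))$, on cohomology, with the equivalence induced by the symplectomorphism $\phi^t$. Now pass to the limit using (W1).
\end{proof}

\subsection{The fiber as a stop}

From now on $c$ is deep and all the $c_i$ are positive, so that $\vartheta_i=\langle\vartheta,v_i\rangle$.

\begin{prop}\label{prop:stop}
There is a stop $V\supset F\cup\Lambda$ such that both functors $\W(F)\leftarrow\W(V)\to\W(\Lambda)$ are equivalences.
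\end{prop}

\begin{proof}
We first round the corners of $E$. Let $G(x,y)\ge\max(x,2y)$ be a smooth convex nondecreasing function, homogeneous of degree one, which equals $\max(x,2y)$ unless $\frac25<y/x<\frac35$. Write $G$ also for $G(\varphi,|W|)$. On the hypersurface $\Sigma=\{G=1\}$ we have $\frac12\le\varphi\le1$ and $ZG=1+O(\delta)$. So $\Sigma$ projects diffeomorphically onto $\partial_\infty X$.

For $g\in\{\varphi,f_1,f_2\}$, let $\hat g$ be the extension of $g|_\Sigma$ which is homogeneous of degree one in $p$. Along $\Sigma$,
\[
d\hat g=dg+\frac{g-Zg}{ZG}\,dG.
\]
By Lemma \ref{l:sl2}, the coefficient of $dG$ is $O(\delta)$, and the brackets of $G$ with $\varphi,f_1,f_2$ are bounded. So the bracket identities of that lemma also hold on $\Sigma$ for $\hat\varphi,\hat f_1,\hat f_2$.

The field $\xi=\{\cdot,\hat f_2\}$ generates a contact flow $\phi^t$ on $\partial_\infty X$. The functions $\ell=\hat f_1/\hat\varphi$ and $h=\hat f_2/\hat\varphi$ on $\partial_\infty X$ satisfy
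\begin{equation}\label{eq:flow}
\xi\ell=1-\ell^2+O(\delta),\qquad\xi h=-(\ell+O(\delta))\,h.
\end{equation}
Put $V_a=\{\ell\ge a\}$ for $0\le a\le1-\sqrt\delta$. By the first equation, $\xi\ell>0$ wherever $0\le\ell\le1-\sqrt\delta$. So the flow maps each $V_a$ into itself, and it maps $V_0$ into $V_a$ in finite time. The set $\mathfrak c=\bigcap_t\phi^t(V_a)$ is therefore independent of $a$. By Lemma \ref{l:shrink}, all the functors $\W(V_a)\to\W(V_{a'})\to\W(\mathfrak c)$, for $a<a'$, are equivalences.

On $V_{2/3}$ we have $G=2|W|$, and hence $V_{2/3}\cap\{h=0\}=F$. By the second equation in \eqref{eq:flow}, the flow maps $F$ into itself, and $h$ decays exponentially along trajectories in $V_{2/3}$. So the invariant set $\mathfrak c$ lies in $F$, and $\mathfrak c=\bigcap_t\phi^t(F)$. Using Lemma \ref{l:shrink} again, we see that $\W(V_0)\to\W(F)$ is an equivalence.

Next, put $\ell^0=\sum\rho_i^0\cos\vartheta_i/\sum\rho_i^0$. This continuous function on $\partial_\infty X$ does not depend on $c$, and $\Lambda=\{\ell^0=1\}$. By Lemma \ref{l:sl2}, $\ell=\ell^0+O(\delta)$. Let $c'$ be another positive deep vector, with associated function $\ell'$ and sets $V'_a$. Then $|\ell-\ell'|<\frac1{10}$, so
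\[
V_0\supset V'_{1/10}\supset V_{2/10}\supset V'_{3/10}.
\]
The composite of any two consecutive induced functors is an equivalence, so all three are equivalences. Therefore $\W(V_0)\to\W(V'_{1-\sqrt{\delta'}})$ is an equivalence.

The set $V'_{1-\sqrt{\delta'}}$ is a neighborhood of $\Lambda$ contained in $\{\ell^0\ge1-2\sqrt{\delta'}\}$. If the depth of $c'$ tends to infinity fast enough, these sets form a decreasing sequence with intersection $\Lambda$. By (W1), $\W(V_0)\to\W(\Lambda)$ is an equivalence. We take $V=V_0$.
\end{proof}

\subsection{Thimbles and vanishing cycles}\label{ss:thimbles}

Assume now that $W$ is Morse on $E$. Let $\pi:E\to\DD$ be obtained from $W$ by adding small constants near the critical points, using cut-off functions supported in the interior, so that the critical values are distinct. It is a Lefschetz fibration with symplectic fibers, and Lemma \ref{l:box} holds with $\pi$ in place of $W$ in the definition of $\lambda_K$. Fix a system of arcs based at $\frac12$.

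We first put $\pi$ in normal form. Let $\partial_hE$ be the face $\{\varphi=1\}$. The flow of $Z^v$ gives a collar $(-\epsilon,0]\times\partial_hE$. On it, $\lambda$ equals $e^s\lambda|_{\partial_hE}$ up to a term which vanishes on the fibers and for $s=0$. Cut off this term in a very thin collar, and extend to all $s\ge0$ by the formula $e^s\lambda|_{\partial_hE}$. This completes the fibers, and we still have $Z_\infty s>0$. On the end, parallel transport commutes with $\partial_s$, so it is complete. We let $\A$ be the weighted category of the resulting vanishing cycles $L_j$ in the completed fiber $(\hat F,\lambda_F)$.

Transport along the rays from the center of $\DD$ identifies the end with a product. There $\lambda=\lambda_F+\alpha$, where $\alpha$ vanishes on the fibers and on radial vectors. Cutting off $\alpha$ far out changes neither the fibers nor $Z_\infty$. We do so, and truncate the fibers where $\lambda=\lambda_F$. Finally, we pull back by a self-map of $\DD$, supported near $\frac12$, which collapses a small half-disc $\DD_+$ to the point $\frac12$.

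For $K\gg0$ these steps are deformations of the Liouville pair $(E,\lambda_K,F)$, and they change the $L_j$ by Hamiltonian isotopies. By Lemma \ref{l:box}, the resulting pair is deformation equivalent to $(E,\lambda,F)$. It is the usual total space of an exact Lefschetz fibration \cite[\S6]{GP}, and $\lambda_K=\lambda_F+K\lambda_\DD$ both near the horizontal boundary and over $\DD_+$.

The next statement is well known in other settings \cite{Se2,Se3}. We give a proof for partially wrapped categories.

\begin{prop}\label{prop:thimbles}
There is a weighted Morita equivalence $\A\to\W(F)$ taking each $L_j$ to its thimble.
\end{prop}

\begin{proof}
Near $F$, write $\lambda_K=\lambda_F+\varrho\,dt$, where $\varrho=4|\pi|^2$ and $t=\frac K8\arg\pi$. The boundary is $\{\varrho=1\}$, and the stop lies at $t=0$. We move the ends of the arcs inside $\DD_+$, so that they arrive radially at distinct points $t_j<0$. We use two such positions.

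\begin{itemize}
\item In the \emph{uncrossed} position the arcs are disjoint, and $t_1<\dots<t_l$.
\item In the \emph{crossed} position $t_1>\dots>t_l$. The arcs traverse a disc $Q\subset\DD_+$ along distinct diameters, and they meet only at its center.
\end{itemize}

To make the thimbles cylindrical, choose compactly supported functions $g_j$ on the fiber with $dg_j=\lambda_F$ on $L_j$. Choose $b(\varrho)$, supported near $1$, with $b(1)=0$ and $b'(1)=1$. The Hamiltonian flow of $-b(\varrho)g_j$ moves the boundary of the $j$-th thimble to the Legendrian $\{(x,t_j-g_j(x)):x\in L_j\}$. A further small isotopy makes the thimble tangent to the Liouville field near its boundary. These isotopies change $t$ by an amount bounded independently of $K$, while the $t_j$ are proportional to $K$. For large $K$ they create no intersections, and the ends occupy disjoint ranges of $t$. The two positions of a thimble are isotopic away from the stop, so they define isomorphic objects $D_j$.

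We wrap $D_i$ by first translating its end past its own range of $t$, and then following the contact field $-t\partial_t-Z_F$, where $Z_F$ is the Liouville field of $\lambda_F$. This isotopy is positive, increases $t$, and converges to the stop. It never returns to the end of $D_i$, and it never meets the end of $D_j$ if $t_j<t_i$. By (W1),
\[
HW(D_i,D_i)=\C,\qquad HW(D_i,D_j)=HF(D_i,D_j)\quad\text{if }t_i>t_j.
\]
The uncrossed position gives $HW(D_i,D_j)=0$ for $i>j$. It follows that the natural weighted functor from the directed Floer category of the crossed thimbles to $\W(F)$ is fully faithful. By (W2) it is a Morita equivalence.

It remains to identify this directed category with $\A$. Its generators are the points of $L_i\cap L_j$ in the fiber over the center of $Q$. Choose regular cylindrical almost-complex structures $J_F$ on $\hat F$. On $\hat F\times Q$, the product $J_F\oplus i$ is invariant under the Liouville flow near infinity, so it extends to a cylindrical structure on the completed total space.

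Let $\psi$ be a polygon with sides on the thimbles. By Stokes' theorem its area is bounded in terms of the $g_j$, independently of $K$. Over $Q$, the map $\pi\circ\psi$ is holomorphic, and it is proper over each open sector cut out by the diameters. If it were not constant, it would cover one of these sectors. This is impossible for large $K$, since the areas of the sectors are proportional to $K$. So $\psi$ lies in the central fiber.

The linearized operator at $\psi$ is the sum of the one in $\hat F$ and a Cauchy-Riemann operator of rank one. The boundary conditions of the latter are lines whose angles decrease within an interval of length less than $\pi$. It has index zero and is therefore invertible, and we can grade the lines so that all its corners have degree zero. Hence $\psi$ is regular, and the moduli spaces agree with those defining $\A$, together with their degrees, weights and coherent orientations.
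\end{proof}

\begin{prop}\label{prop:exact}
The category $\A$ satisfies the hypotheses of Proposition \ref{prop:recog}.
\end{prop}

\begin{proof}
By Propositions \ref{prop:thimbles} and \ref{prop:stop} and \S\ref{ss:wrapped}, we have an equivalence
\[
\Phi:D(\A)\simeq D(\W(F))\simeq D(\W(\Lambda))\simeq\db Y.
\]
The middle equivalence commutes with the functors to $D(\W(\emptyset))$. So $H^0(T,\Phi P)=HW^0(L_*,P)$, computed in $\W(\emptyset)$. The functor $\A\to\W(\emptyset)$ is weighted, so this group is graded by weight when $P\in\Tw\A$, and morphisms act with the correct degrees. By Lemma \ref{l:loops} it is a graded $\C[M]$-module.
\end{proof}

\section{Non-exact K\"ahler forms and general superpotentials}\label{sec:general}

\subsection{Existence of thimbles}

To apply Lemma \ref{l:deform}, we must keep the thimbles from escaping during a deformation. We do this by making the K\"ahler potential very convex near the boundary, an idea taken from \cite[\S6.2]{GP}.

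\begin{lemma}\label{l:complete}
Let $(W,\varphi)$ be convex over $\DD_r$, and let $\frac34<a\le1$. Let $\chi$ be a convex nondecreasing function on $(-\infty,a)$ with $\chi'(x)=1/(a-x)$ near $a$. Let $\omega'$ be a K\"ahler form on a neighborhood of $\{\varphi\le a\}$. Then parallel transport for $\omega'+dd^c\chi(\varphi)$ along a path in $\DD_r$ never reaches $\{\varphi=a\}$.
\end{lemma}

\begin{proof}
Put $s=a-\varphi$. Near $s=0$, up to constant factors, the Hermitian metric is
\[
g=g'+s^{-1}\partial\bar\partial\varphi+s^{-2}|\partial\varphi|^2.
\]
By convexity, there are bounded $(1,0)$-vector fields $\zeta_0$ and $\nu$ near the boundary on which $(dW,\partial\varphi)$ takes the values $(1,0)$ and $(0,1)$. Let $\zeta$ be the horizontal lift of $1\in\C$. It is the shortest lift, so $g(\zeta,\zeta)\le g(\zeta_0,\zeta_0)=O(1/s)$. As $\partial\bar\partial\varphi$ is positive, $\zeta$ is bounded. The equation $g(\zeta,\nu)=0$ now gives $\partial\varphi(\zeta)=O(s)$. So $\log s$ has bounded derivative along horizontal paths.
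\end{proof}

\begin{lemma}\label{l:newton}
Let $W_t$ be a compact family of non-degenerate Laurent polynomials with Newton polytope $\Delta$. Then $|dW_t|\to\infty$ at infinity, uniformly in $t$, for any invariant metric. Given $c$ and $r_0$, the forms $dW_t$ and $\partial\varphi_c$ are linearly independent on $\{|W_t|\le r_0\}$ outside a fixed compact set.
\end{lemma}

\begin{proof}
Let $z_\nu\to\infty$ and $t_\nu\to t$. Put $\mu_\nu=\max_{v\in\Delta\cap N}|z_\nu^v|$, which tends to infinity. We pass to a subsequence that converges in the projective toric variety of $\Delta$. We may then assume that, for some proper face $\Gamma$ and some $z\in X$, the ratio $z_\nu^v/\mu_\nu$ tends to $z^v$ for $v\in\Gamma$ and to $0$ otherwise.

In an invariant frame, $dW_{t_\nu}(z_\nu)/\mu_\nu$ tends to $dW_{t,\Gamma}(z)\ne0$. This proves the first claim. Similarly, $2\partial\varphi_c(z_\nu)/\mu_\nu$ tends to $\sum_{v_i\in\Gamma}|c_iz^{v_i}|v_i$. Evaluate both limits on a vector $m\in M_\R$ which equals $1$ on $\Gamma$. The second gives a positive number. The first gives $W_{t,\Gamma}(z)$, which vanishes if the values $W_{t_\nu}(z_\nu)$ are bounded. In that case the two limits are linearly independent.
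\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We first construct a smooth path of pairs $(W_t,\varphi_t)$, with $W_t$ Morse on $\{\varphi_t\le1\}$, all convex over one disc $\DD_r\subset\DD$. The path will start at the given superpotential, up to a positive factor, with the given thimbles contained in $\{\varphi_0<1\}$. It will end at $(W_c,\varphi_c)$ for some positive deep $c$. Recall that a generic Laurent polynomial with support $\{v_i\}$ or $\Delta\cap N$ is Morse and non-degenerate, by generic smoothness (see also \cite{Ko}). The positive deep vectors are Zariski dense, so we can choose such a generic $c$ among them.

In case (b), the deep vectors form a connected open set, because depth is a concave function of the numbers $\log|c_i|$. A generic path in this set has the required properties, by Lemma \ref{l:box}.

In case (a), the non-degenerate Morse polynomials with Newton polytope $\Delta$ form a connected open set, and we join $W$ to $W_c$ in it. Choose $r_0$ so that the interior of $\DD_{r_0}$ contains the given arcs and all critical values along the path. By Lemma \ref{l:newton}, for large $R$ the pairs $(W_t/R,\varphi_c/R)$ are convex over $\DD_{r_0/R}$, and the given thimbles lie in $\{\varphi_c<R\}$. The last pair is $(W_{c/R},\varphi_{c/R})$. Passing from $c$ to $c/R$ adds $\log R$ times the anticanonical divisor. Since this divisor is nef, $c/R$ is still deep.

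Next, choose $\frac34<a_0<a<1$ such that the thimbles lie in $\{\varphi_0<a_0\}$. Choose $\chi$ as in Lemma \ref{l:complete}, vanishing on $(-\infty,a_0]$. Replace $(U,\omega)$ by $\{\varphi_0<a\}$ with the form $\omega+dd^c\chi(\varphi_0)$. This does not change the thimbles or, by the maximum principle, the category $\A$. We now make three deformations. During each of them the thimbles exist by Lemma \ref{l:complete}, so $\A$ is unchanged by Lemma \ref{l:deform}.

\begin{enumerate}
\item Move the K\"ahler form linearly to $dd^c(\varphi_0+\chi(\varphi_0))$. Slide the base point to $r\in\partial\DD_r$, through the gap between the last arc and the first.

\item Separate coincident critical values by adding small constants near the critical points, as in \S\ref{ss:thimbles}. At the same time, spread each shared arc into nearby arcs in the chosen order. This does not affect $W_0$ near the base fiber or where $\varphi_0\ge\frac34$.

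\item Follow the path $(W_t,\varphi_t)$, with the forms $dd^c(\varphi_t+\chi(\varphi_t))$. Let the small constants vary generically with $t$, so that the critical values stay distinct, and carry the arcs along by an isotopy of $\DD_r$. At the end, slide the base point from $r$ to $\frac12$.
\end{enumerate}

We have reached the fibration $\pi$ of \S\ref{ss:thimbles}, with the exact form $dd^c(\varphi+\chi(\varphi))$. Restrict it to a set $\{\varphi\le a'\}$, with $\frac34<a'<a$, whose interior contains the thimbles. Then scale $\chi$ down to zero, and move $a'$ to $1$. This is a deformation of exact Lefschetz fibrations with Liouville fibers. After completing the fibers as in \S\ref{ss:thimbles}, it changes the vanishing cycles by exact isotopies. So $\A$ is quasi-isomorphic, as a weighted category, to the category of Proposition \ref{prop:exact}. Propositions \ref{prop:twist} and \ref{prop:recog} now give
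\[
D(\FS(W,\{\gamma_j\}))\simeq D(\A^\beta)\simeq\db{Y_\theta}.
\]

Finally, let $\theta$ be given, and choose an alternating form $\eta$ on $M$ with $e^\eta=q(\theta)$. Choose $B$ in the class $\mathrm{Im}\,\eta$. The class $-\mathrm{Re}\,\eta$ has a representative $\sum b_{ij}(d\vartheta^i\wedge d\vartheta^j+du^i\wedge du^j)$ of type $(1,1)$, where $u^j,\vartheta^j$ are coordinates in a basis of $M$. Adding a large multiple of the exact form $\sum du^j\wedge d\vartheta^j$ gives an invariant K\"ahler form $\omega'$ in this class. In case (a) the thimbles exist for $\omega'$, by Lemma \ref{l:newton}. In case (b) they exist for $\omega'-dd^c\log(1-\varphi_c)$, by Lemma \ref{l:complete}. \qed

\section{Further remarks}\label{sec:remarks}

\subsection{Completeness of the toric family}

The family of Theorem \ref{thm:main} has $\binom n2$ parameters. In dimension at least three, its very general member has no other deformations.

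\begin{prop}\label{prop:complete}
Assume that $n\ge3$ and that $q=q(\theta)$ is injective on $\Lambda^2M$. Then variation of $[B+i\omega]$ induces an isomorphism $H^2(U,\C)\simeq HH^2(\db{Y_\theta})$.
\end{prop}

\begin{proof}
The reduced Hochschild complex of $\A^\beta$ is finite-dimensional and splits by weight. Rescale its cochains of weight $m$ by $\beta(a_1,\dots,a_d)$. The differential becomes that of $\A$, except that an argument $a$ to the left of the cochain acquires a factor $\beta(|a|,m)$, and one to the right acquires $\beta(m,|a|)$.

By the proof of Proposition \ref{prop:recog}, the weights on $\A$ correspond to the action of $T$ on $Y$. So the weight $m$ part of $HH^*(\A^\beta)$ is the weight $m$ part of $\mathrm{Ext}^*_{Y\times Y}(\cO_{\rm diag},\cO_{{\rm graph}(t)})$, where $t=q(m,\cdot)^{\pm1}\in T$ \cite{BFN}.

The components of the fixed stack of $t$ are indexed by the lifts $\tilde t\in(\C^*)^k$ of $t$ for which $I=\{i:\tilde t_i\ne1\}$ is a cone. The component of $\tilde t$ is $Y_I=\{x_i=0,\ i\in I\}$. A local Koszul computation (see \cite{ACH}) shows that the local-to-global spectral sequence for these Ext groups has the terms
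\[
H^a(Y_I,\Lambda^bT_{Y_I}\otimes\det N_{Y_I/Y})\quad\text{in total degree }a+b+|I|.
\]
Suppose that such a term contributes to degree $2$ and weight $m$. For $i\in I$, the $i$-th factor of $(\C^*)^k$ acts trivially on $Y_I$ and non-trivially on $\det N_{Y_I/Y}$. Hence $\langle m,v_i\rangle\ne0$ for all $i\in I$. Moreover, $q(m,\cdot)$ is trivial on the lattice $M_I$ orthogonal to the $v_i$, $i\in I$. This lattice is nonzero, because $|I|\le2<n$.

If $m\ne0$, the injectivity of $q$ forces $M_I\subset\mathbb Qm$. Then $m\in M_I$ and $I\ne\emptyset$, a contradiction. So $m=0$ and $I=\emptyset$, and only the groups $H^a(Y,\Lambda^bT_Y)^T$ contribute.

The Euler sequence resolves $\Lambda^bT_Y$ by sums of line bundles of effective toric divisors. The invariant cohomology of each such line bundle is $\C$, in degree $0$. Taking invariant cohomology thus gives the Koszul resolution of $\Lambda^bN_\C$ associated with $\C^k\to N_\C$. Therefore $\dim HH^2\le\binom n2$.

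It remains to prove injectivity. The open orbit gives a localization of $\db{Y_\theta}$, namely the derived category of the quantum torus with basis $\{y^m\}$. There, a variation $\eta'$ of $\eta$ induces the cocycle $\frac12\eta'(m,m')\,y^my^{m'}$. A coboundary of weight zero has coefficients symmetric in $m$ and $m'$, so this class vanishes only if $\eta'=0$.
\end{proof}

\subsection{Non-toric deformations}

Both hypotheses of Proposition \ref{prop:complete} are needed. Toric noncommutative planes deform to the elliptic ones, whose mirrors are obtained by compactifying the fibers of $W$ \cite{AKO2}. In higher dimensions, Matviichuk, Pym and Schedler \cite{MPS} use a similar weight decomposition of Hochschild cohomology to construct non-toric deformations of $\mathbb P^n_\theta$ for special values of $\theta$. We expect their mirrors to be partial compactifications of $X$ over which the class $\exp(i[B+i\omega])$ extends. We do not prove this here.

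\end{document}
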